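\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Pic}{\operatorname{Pic}}

\title[Kodaira fibrations of signature four]{Kodaira fibrations of signature four and square roots of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Kodaira fibration is a non-isotrivial family of smooth curves over a smooth complete curve. Its base has genus at least $2$, and its signature is a positive multiple of $4$; the smallest signature previously attained was $16$. We prove that every positive multiple of $4$ occurs for every base genus at least $2$. In particular, every hyperelliptic curve is the base of a Kodaira fibration of signature $4$ and fibre genus $11$. The proof extracts a square root of the diagonal of a genus $2$ curve on an \'etale cover which is not a product, and then passes to quadratic twists. We also obtain smooth surface bundles of signature $4$ over the surface of genus $2$ in every fibre genus $g\ge 11$, where the earlier range was $g\ge 15$.
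\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

How little can a complete family of smooth curves vary, if it varies at all? A \emph{Kodaira fibration} is a smooth, non-isotrivial morphism $f\colon X\to B$ with connected fibres from a complex projective surface to a smooth curve. We write $g$ for the genus of the fibres and $b$ for that of the base; necessarily $g\ge3$ and $b\ge 2$ \cite{Kas}. The variation of the family is measured by the degree of the Hodge bundle $f_*\omega_{X/B}$. This is a positive integer, and Riemann--Roch relates it to the signature of $X$:
\[
\sigma(X)=4\deg f_*\omega_{X/B}.
\]
The first examples, due to Kodaira, Atiyah and Hirzebruch \cite{Kod,At,Hir}, thus showed that the signature is not multiplicative in fibre bundles; see \cite{Cat} for a survey. Among \emph{differentiable} surface bundles over surfaces, every multiple of $4$ is a signature \cite{Mey}. For Kodaira fibrations the corresponding question has remained open. To our knowledge, no example of signature $4$, $8$ or $12$ has appeared; see \cite{LLR,PS}.

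The simplest case of our construction can be explained in a few lines. Let $C$ be a curve of genus $2$, and let $\Delta\subset C\times C$ be the diagonal, so that $\Delta^2=-2$. Suppose that $\Delta$ becomes divisible by $2$ on an \'etale cover $Y\to C\times C$ of degree $N$. The double cover of $Y$ branched along the preimage of $\Delta$ then has signature $N$. The classical way to arrange divisibility is to kill the whole of $H^1(C,\F)$ on one factor, which costs $N=16$. However, one can write
\[
[\Delta]=u_1v_1+u_2v_2\quad\text{with}\quad u_i,v_i\in H^1(C\times C,\F),
\]
where each $u_i$ involves both factors. It is then enough to kill $u_1$ and $u_2$, which costs only $N=4$.

\subsection*{Signature and base genus}

Pulling a family back to a cover of its base multiplies the signature by the degree, so it cannot produce signature $4$ over curves of higher genus. Instead we make the square root of the diagonal compatible with the hyperelliptic involution, and take quadratic twists. These raise the genus of the base and leave the signature unchanged. We obtain a complete description of the pairs $(b,\sigma)$.

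\begin{maintheorem}\label{main1}
A Kodaira fibration with base genus $b$ and signature $\sigma$ exists if and only if $b\ge 2$ and $\sigma$ is a positive multiple of $4$. Every hyperelliptic curve of genus at least $2$ is the base of a Kodaira fibration with fibre genus $11$ and signature $4$.
\end{maintheorem}

For $b=2$ our surfaces are \emph{double \'etale} Kodaira fibrations in the sense of Catanese and Rollenske \cite{CR}. The minimal signature is therefore $4$ in that class as well. The surfaces of signature $4$ with $b=2$ have $c_1^2=92$, $c_2=40$ and $\chi(\cO)=11$.

\subsection*{Earlier constructions}

The use of branched covers goes back to \cite{Kod,At,Hir}. It was refined by Bryan, Donagi and Stipsicz \cite{BDS} and by Bryan and Donagi \cite{BD}, whose examples include signature $16$ over a base of genus $2$. Lee, L\"onne and Rollenske \cite{LLR} searched systematically for double Kodaira fibrations of small signature, and found further examples of signature $16$.

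Causin and Polizzi \cite{CP} introduced Galois covers of $C\times C$, branched along the diagonal, whose groups are Heisenberg groups. We follow them in relating such covers to expressions for $[\Delta]$ as a sum of cup products. Polizzi and Sabatino \cite{PS} showed that the least signature of a Galois cover branched along the diagonal is again $16$, attained by the extra-special groups of order $32$. Our basic cover of $C\times C$ has degree $8$ and is not Galois. It is a free quotient of one of their surfaces (Remark \ref{rem:closure}), a possibility which seems to have gone unnoticed.

\subsection*{Differentiable surface bundles}

The problem of finding small surface bundles with non-zero signature appears as Problem 2.18 in Kirby's list \cite{Kirby}. Endo, Korkmaz, Kotschick, Ozbagci and Stipsicz \cite{EKKOS} realised signature $4$ over a base of genus $9$. Baykur and Korkmaz \cite{BK} reached base genus $2$ for all $g\ge15$. Both papers use relations in mapping class groups. Our algebraic examples have differentiable sections of self-intersection zero, so the standard stabilisation argument applies to them and gives a larger range.

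\begin{maintheorem}\label{main2}
For every $g\ge11$ there is an oriented surface bundle with fibre genus $g$, base genus $2$ and signature $4$.
\end{maintheorem}

\subsection*{Smaller fibres}

We do not determine the least fibre genus for which signature $4$ occurs holomorphically. For signature $8$, the method gives fibres of smaller genus.

\begin{maintheorem}\label{main3}
There are Kodaira fibrations of signature $8$ with $(g,b)=(7,3)$ and with $(g,b)=(6,5)$.
\end{maintheorem}

\section{Definitions and precise statements}

We first isolate the data from which our fibrations are built, and then state Theorems \ref{thmA} and \ref{thmB}, which refine Main Theorems \ref{main1} and \ref{main2}.

\subsection{Conventions}

We work over $\mathbb C$. Curves and surfaces are smooth, projective and connected, except that branch divisors and fibre products may be disconnected. We identify $H^1(Z,\F)$ with $\operatorname{Hom}(\pi_1(Z),\F)$, and also with $\Pic(Z)[2]$ when $Z$ is projective. On a product of two curves, an unprimed cohomology class is pulled back from the first factor, and a primed class from the second.

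\subsection{Branch pairs}

\begin{definition}
A \emph{branch pair} over a curve $B$ consists of
\begin{enumerate}
\item a surface $Y$ and a smooth morphism $p\colon Y\to B$ with connected fibres of genus $h\ge2$, such that $K_{Y/B}^2=0$;
\item a divisor $D\subset Y$ which is \'etale over $B$ of degree $d>0$, such that $\kappa=K_{Y/B}\cdot D$ is positive.
\end{enumerate}
We call $(h,d,\kappa)$ its \emph{type}. The pair is \emph{even} if $\cO(D)$ is a square in $\Pic(Y)$.
\end{definition}

Isomorphism classes of square roots of $\cO(D)$ correspond to double covers of $Y$ branched along $D$. By the Riemann existence theorem, these correspond in turn to homomorphisms $\pi_1(Y\setminus D)\to\F$ taking the value $1$ on every meridian of $D$. Both bijections are compatible with pullback and with the action of $H^1(Y,\F)$.

\begin{lemma}\label{lem:even}
A branch pair is even if the class of $D$ in $H^2(Y,\F)$ vanishes.
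\end{lemma}
\begin{proof}
In this case $[D]=2c$ for some $c\in H^2(Y,\Z)$. The class $c$ has type $(1,1)$, so it is the first Chern class of a line bundle. We conclude because $\Pic^0(Y)$ is divisible.
\end{proof}

The next lemma is the classical computation of \cite{At,Hir}.

\begin{lemma}\label{lem:cover}
Let $(Y,D)$ be an even branch pair of type $(h,d,\kappa)$ over $B$, and let $X\to Y$ be any double cover branched along $D$. Then $X\to B$ is a Kodaira fibration with
\[
g=2h-1+\frac d2,\qquad \sigma(X)=\frac\kappa2.
\]
\end{lemma}
\begin{proof}
Since $D$ is \'etale over $B$, the morphism $X\to B$ is smooth. Its fibres are double covers of genus $h$ curves with $d>0$ branch points, so they are connected and have the stated genus.

We have $c_2(X)=4(g-1)(b-1)$ and $K_X^2=K_{X/B}^2+8(g-1)(b-1)$. The signature theorem therefore gives $3\sigma(X)=K_{X/B}^2$. Adjunction for the \'etale map $D\to B$ gives $D^2=-\kappa$, and hence
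\[
K_{X/B}^2=2\left(K_{Y/B}+\tfrac12D\right)^2=2\kappa-\tfrac12\kappa=\tfrac32\kappa .
\]
An isotrivial smooth family of curves of genus at least $2$ becomes a product after a finite \'etale base change, so it has signature $0$. Thus $X\to B$ is not isotrivial.
\end{proof}

\subsection{Statements}

\begin{lettertheorem}\label{thmA}
Let $k$ and $n$ be positive integers.
\begin{enumerate}
\item For every curve $C$ of genus $2$ there is a surface $X_{k,n}$ of signature $4kn$, which is a cover of $C\times C$ of degree $8kn$ branched exactly along the diagonal. The two projections induce Kodaira fibrations on $X_{k,n}$ with
\[
(g,b)=(10n+1,\,k+1)\quad\text{and}\quad(g,b)=(10k+1,\,n+1).
\]
\item For every $b\ge k+1$ there is a Kodaira fibration with fibre genus $10n+1$, base genus $b$ and signature $4kn$.
\item Every hyperelliptic curve of genus at least $2$ is the base of a Kodaira fibration with fibre genus $10n+1$ and signature $4n$.
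\end{enumerate}
\end{lettertheorem}

Main Theorem \ref{main1} follows from (3) and the necessary conditions recalled in the introduction. Taking $n=1$ in (2) shows that, in the fixed fibre genus $11$, all of the signatures $4,8,\dots,4(b-1)$ occur over bases of genus $b$.

\begin{lettertheorem}\label{thmB}
For all $n\ge1$ and $g\ge10n+1$ there is a differentiable oriented surface bundle with fibre genus $g$, base genus $2$ and signature $4n$.
\end{lettertheorem}

\section{Invariance under quadratic twists}\label{sec:twists}

In this section we show that a branch pair with a suitable involution can be moved to other base curves without changing its type. Some care is needed to keep the pair even. We do not ask for an invariant square root of $\cO(D)$, but only for the following weaker condition.

\begin{definition}
A \emph{symmetry} of a branch pair $(p\colon Y\to B,D)$ consists of an involution $\tau$ of $Y$ and a line bundle $\cM$ on $Y$ such that
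\begin{enumerate}
\item $\tau$ preserves $D$ and covers a non-trivial involution $\bar\tau$ of $B$;
\item $\tau^*\cM\cong\cM$;
\item $\cM^{\otimes2}(-D)$ lies in $p^*\Pic^0(B)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:twist}
Let $(Y,D)$ be a branch pair over $B$ with a symmetry $(\tau,\cM)$, and put $T=B/\bar\tau$. Let $B'\to T$ be a connected double cover whose branch locus contains that of $B\to T$. Then there is an even branch pair over $B'$ of the same type as $(Y,D)$.
\end{proposition}
\begin{proof}
Let $\widetilde B$ be the normalisation of $B\times_TB'$. The hypothesis on branch loci implies that $\widetilde B\to B'$ is an \'etale double cover. Its deck involution $\rho$ covers $\bar\tau$. Set $\widetilde Y=Y\times_B\widetilde B$. The involution $(\tau,\rho)$ acts freely on $\widetilde Y$, and we write $Y'$ for the quotient. We have maps of degree $2$
\[
Y\xleftarrow{\ q\ }\widetilde Y\xrightarrow{\ q'\ }Y'.
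\]
The induced morphism $p'\colon Y'\to B'$ becomes $\widetilde Y\to\widetilde B$ after the \'etale base change $\widetilde B\to B'$. It is therefore smooth, with connected fibres of genus $h$. The invariant divisor $q^*D$ descends to a divisor $D'\subset Y'$ which is \'etale of degree $d$ over $B'$. Since $q^*K_{Y/B}=q'^*K_{Y'/B'}$ and $\deg q=\deg q'$, we find
\[
K_{Y'/B'}^2=0,\qquad K_{Y'/B'}\cdot D'=\kappa .
\]

It remains to prove that $(Y',D')$ is even. Choose an isomorphism $\theta\colon\tau^*\cM\to\cM$. The composite $\theta\circ\tau^*\theta$ is a non-zero scalar, and after rescaling $\theta$ we may assume that it is $1$. Then $q^*\cM$ descends to a line bundle $\cM'$ on $Y'$. The bundle $\cM'^{\otimes2}(-D')$ is trivial on every fibre of $p'$, so it is of the form $p'^*A$ with $A\in\Pic(B')$. Its pullback to $\widetilde Y$ is $q^*(\cM^{\otimes2}(-D))$, which is numerically trivial. Hence $A$ has degree $0$, so it is a square, and so is $\cO(D')$.
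\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

Fix a curve $C$ of genus $2$, with hyperelliptic involution $\iota$.

\subsection{The class of the diagonal}\label{sec:diagonal}

Any symplectic basis of $H^1(C,\Z)$ would do for Theorem \ref{thmA}. We choose one which will also serve for Theorem \ref{thmB}.

Identify $C$ topologically with the double of a pair of pants $P$. Let $\Theta\subset P$ be a spine consisting of two vertices joined by three edges. We write $i\colon\Theta\to C$ for the inclusion. Folding $C$ onto $P$ and then collapsing gives a retraction $r\colon C\to\Theta$, so that
\[
H^1(C,\Z)=r^*H^1(\Theta,\Z)\oplus\ker i^*.
\]
The first summand is isotropic because $H^2(\Theta,\Z)=0$. The second is isotropic because it is spanned by the Poincar\'e duals of the boundary curves of $P$, which are disjoint. We can therefore choose bases $\alpha_1,\alpha_2$ of the first summand and $\beta_1,\beta_2$ of the second with $\alpha_j\beta_l=\delta_{jl}\,\omega$, where $\omega$ is the class of a point.

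We use the same letters for the reductions modulo $2$. In $H^2(C\times C,\F)$ we have
\begin{equation}\label{eq:kunneth}
[\Delta]=\omega+\omega'+\alpha_1\beta_1'+\beta_1\alpha_1'+\alpha_2\beta_2'+\beta_2\alpha_2'.
\end{equation}
Define four classes in $H^1(C\times C,\F)$ by
\begin{equation}\label{eq:uv}
\begin{aligned}
u_1&=\alpha_1+\alpha_2', &\qquad v_1&=\beta_1+\beta_2+\beta_1',\\
u_2&=\alpha_2+\alpha_1'+\alpha_2', & v_2&=\beta_1+\beta_2'.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:uv}
We have $[\Delta]=u_1v_1+u_2v_2$. The classes $u_1,u_2,v_1,v_2$ restrict to a basis of $H^1(C,\F)$ on every fibre of either projection.
\end{lemma}
\begin{proof}
Expanding the products gives
\begin{align*}
u_1v_1&=\omega+\alpha_1\beta_1'+\beta_1\alpha_2'+\beta_2\alpha_2',\\
u_2v_2&=\omega'+\alpha_2\beta_2'+\beta_1\alpha_1'+\beta_1\alpha_2',
\end{align*}
and the sum of these is \eqref{eq:kunneth}. The second claim is visible from \eqref{eq:uv}.
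\end{proof}

Let $Y\to C\times C$ be the \'etale cover of degree $4$ defined by $(u_1,u_2)$. Let $D\subset Y$ be the preimage of $\Delta$, and let $p\colon Y\to C$ be induced by the first projection. By Lemma \ref{lem:uv} the fibres of $p$ are connected, of genus $5$. The class $K_{Y/C}$ is the pullback of $K_C$ from the second factor, and $D$ is \'etale of degree $4$ over each factor. Thus $(Y,D)$ is a branch pair of type $(5,4,8)$. It is even by Lemmas \ref{lem:even} and \ref{lem:uv}. Lemma \ref{lem:cover} now gives a Kodaira fibration over $C$ with fibre genus $11$ and signature $4$.

\subsection{A cochain defining the square root}

To construct a symmetry of $(Y,D)$ we need a description of a square root of $\cO(D)$ on which automorphisms can be followed. Put $U=(C\times C)\setminus\Delta$. Let $\Pi$ be the fundamental group of $U$, based at a pair of distinct Weierstrass points. Then
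\[
\Pi_0=\ker u_1\cap\ker u_2\subset\Pi
\]
is the fundamental group of $Y\setminus D$. The kernel $\Pi_1$ of $\Pi\to\pi_1(C\times C)$ is generated by the meridians of $\Delta$, and is contained in $\Pi_0$.

The class $[\Delta]$ vanishes on $U$, and the natural map $H^2(\Pi,\F)\to H^2(U,\F)$ is injective. By Lemma \ref{lem:uv} there is therefore a function $\chi\colon\Pi\to\F$ such that
\begin{equation}\label{eq:cochain}
\chi(\gamma\delta)=\chi(\gamma)+\chi(\delta)+u_1(\gamma)v_1(\delta)+u_2(\gamma)v_2(\delta)
\end{equation}
for all $\gamma,\delta\in\Pi$. Its restriction to $\Pi_0$ is a homomorphism.

\begin{lemma}\label{lem:chi}
For $\gamma\in\Pi$ and $\delta\in\Pi_0$ we have
\begin{equation}\label{eq:conj}
\chi(\gamma\delta\gamma^{-1})=\chi(\delta)+u_1(\gamma)v_1(\delta)+u_2(\gamma)v_2(\delta).
\end{equation}
Moreover, $\chi$ takes the value $1$ on every meridian of $\Delta$.
\end{lemma}
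\begin{proof}
For the first claim, apply \eqref{eq:cochain} to both sides of $(\gamma\delta\gamma^{-1})\cdot\gamma=\gamma\cdot\delta$.

The meridians are conjugate in $\Pi$ and are killed by the $v_j$. By \eqref{eq:conj}, the function $\chi$ takes the same value on all of them. Suppose that this value is $0$. Then $\chi$ vanishes on $\Pi_1$, so by \eqref{eq:cochain} it descends to $\pi_1(C\times C)$. The same equation now shows that $u_1v_1+u_2v_2=0$ in $H^2(C\times C,\F)$. This contradicts Lemma \ref{lem:uv}, since $\Delta$ has intersection number $1$ with a fibre.
\end{proof}

We write $\cL$ for the square root of $\cO(D)$ corresponding to $\chi|_{\Pi_0}$.

\begin{remark}\label{rem:closure}
Equation \eqref{eq:cochain} says that $(u_1,u_2,v_1,v_2,\chi)$ is a homomorphism from $\Pi$ to the Heisenberg group of order $32$. It is surjective, and the corresponding cover of $C\times C$ is one of the surfaces of signature $16$ studied in \cite{PS}. The double cover of $Y$ given by $\cL$ is its quotient by the non-normal subgroup $\{u_1=u_2=\chi=0\}$ of order $4$. This subgroup acts freely, because it meets the central inertia group trivially.
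\end{remark}

\subsection{The symmetry}

\begin{proposition}\label{prop:symmetry}
The branch pair $(Y,D)$ has a symmetry $(\tau,\cM)$ in which $\tau$ covers the involution $\iota\times\iota$ of $C\times C$.
\end{proposition}
\begin{proof}
The involution $\iota\times\iota$ preserves $U$ and fixes the base point, so it induces an automorphism $\iota_*$ of $\Pi$. Since $\iota$ acts as $-1$ on $H^1(C,\Z)$, the homomorphisms $u_j$ and $v_j$ are invariant under $\iota_*$. Hence $\chi\circ\iota_*$ also satisfies \eqref{eq:cochain}, and
\[
\ell=\chi\circ\iota_*+\chi
\]
is a homomorphism $\Pi\to\F$. By Lemma \ref{lem:chi} it kills the meridians, so it belongs to $H^1(C\times C,\F)$. By the second claim of Lemma \ref{lem:uv} we can write
\[
\ell=c_1v_1+c_2v_2+e_1u_1+e_2u_2+\epsilon,
\]
where $c_j,e_j\in\F$ and $\epsilon$ comes from the first factor.

Let $\tau_0$ be the lift of $\iota\times\iota$ to $Y$ which fixes the base point. It is an involution, and it commutes with the deck group $\F^2$ because the $u_j$ are invariant. Choose $\gamma\in\Pi$ with $u_j(\gamma)=c_j$ for $j=1,2$. Let $t$ be the associated deck transformation, and put $\tau=t\tau_0$. This is again an involution preserving $D$. The $u_j$ vanish on $\Pi_0$, so \eqref{eq:conj} gives
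\[
\tau^*\chi=\tau_0^*(\chi+c_1v_1+c_2v_2)=\chi+\ell+c_1v_1+c_2v_2=\chi+\epsilon
\]
in $H^1(Y\setminus D,\F)$. Regarding $\epsilon$ as a $2$-torsion line bundle on $C$, this says that $\tau^*\cL\cong\cL\otimes p^*\epsilon$.

Choose $N\in\Pic^0(C)$ with $N^{\otimes2}\cong\epsilon$, and set $\cM=\cL\otimes p^*N$. As $\iota^*N\cong N^{-1}$, we obtain
\[
\tau^*\cM\cong\cL\otimes p^*(\epsilon\otimes N^{-1})\cong\cM,
\qquad
\cM^{\otimes2}(-D)\cong p^*\epsilon.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}\label{sec:conclusion}

For $m\ge1$, let $C_m\to C$ be the cyclic \'etale cover defined by the reduction of $\beta_1$ modulo $m$. It has genus $m+1$. Set
\[
Y_{k,n}=Y\times_{C\times C}(C_k\times C_n),
\]
and let $D_{k,n}$ be the preimage of $D$.

\textbf{Part (1).} A fibre of $Y_{k,n}\to C_k$ is the \'etale cover of $C$ defined by
\[
(\alpha_2,\ \alpha_1+\alpha_2,\ \beta_1)\colon H_1(C,\Z)\to\F\times\F\times\Z/n.
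\]
This map is surjective, because the three classes form part of a basis of $H^1(C,\Z)$. The fibre is therefore connected, of genus $4n+1$. The divisor $D_{k,n}$ is \'etale of degree $4n$ over $C_k$, and of degree $4kn$ over the second factor $C$. Hence $(Y_{k,n},D_{k,n})$ is a branch pair over $C_k$ of type
\begin{equation}\label{eq:type}
(4n+1,\ 4n,\ 8kn).
\end{equation}
It is even, since it is pulled back from an even pair. Let $X_{k,n}$ be any double cover of $Y_{k,n}$ branched along $D_{k,n}$. By Lemma \ref{lem:cover}, the map $X_{k,n}\to C_k$ is a Kodaira fibration with fibre genus $10n+1$ and signature $4kn$. The fibres of $Y_{k,n}\to C_n$ are defined by $(\alpha_1,\alpha_2,\beta_1)$, and the same argument applies with $k$ and $n$ exchanged.

\textbf{Part (2).} Since $\iota^*\beta_1=-\beta_1$, the involution $\iota$ lifts to $C_m$. A lift $\iota_m$ fixing a point above a Weierstrass point is again an involution. With $(\tau,\cM)$ as in Proposition \ref{prop:symmetry}, the involution $(\tau,\iota_k,\iota_n)$ and the pullback of $\cM$ form a symmetry of $(Y_{k,n},D_{k,n})$.

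Put $T=C_k/\iota_k$. Enlarge the branch locus of $C_k\to T$, which is non-empty, by $2(b-k-1)$ further points. The resulting reduced divisor has even degree, so it is the branch locus of a connected double cover $B'\to T$. By Riemann--Hurwitz, $B'$ has genus $b$. Proposition \ref{prop:twist} gives an even branch pair of type \eqref{eq:type} over $B'$, and we conclude by Lemma \ref{lem:cover}.

\textbf{Part (3).} Let $B'\to\mathbb P^1$ be hyperelliptic of genus at least $2$. Choose six of its branch points, and take $C$ to be the double cover of $\mathbb P^1$ branched at them. The argument for (2) now applies to $B'$, with $k=1$ and $T=\mathbb P^1$. \qed

\section{Proof of Theorem \ref{thmB}}

We keep the notation of Section \ref{sec:A}. Recall that $X_{1,n}$ could be any double cover of $Y_{1,n}$ branched along $D_{1,n}$.

\begin{lemma}\label{lem:section}
The double cover can be chosen so that the first fibration $X_{1,n}\to C$ has a differentiable section with trivial normal bundle.
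\end{lemma}
\begin{proof}
Let $\psi$ be an automorphism of $\Theta$ which exchanges the two vertices and permutes the three edges cyclically. It has no fixed point, and it acts with order $3$ on $H^1(\Theta,\F)$. Put
\[
\varphi=i\circ\psi\circ r\colon C\to C.
\]
A fixed point of $\varphi$ would lie in $\Theta$ and be fixed by $\psi$. The graph of $\varphi$ is therefore disjoint from $\Delta$.

The group $\mathrm{GL}_2(\F)$ has two elements of order $3$, which are inverse to each other. After replacing $\psi$ by its inverse if necessary, we have
\[
\varphi^*\alpha_2=\alpha_1,\qquad\varphi^*(\alpha_1+\alpha_2)=\alpha_2
\]
modulo $2$. By \eqref{eq:uv}, both $u_1$ and $u_2$ vanish on the graph of $\varphi$. So does the integral class $\beta_1'$, because $i^*\beta_1=0$. The graph thus lifts to a continuous section
\[
s\colon C\to Y_{1,n}\setminus D_{1,n}.
\]

Pulling back the double cover along $s$ gives a class in $H^1(C,\F)$. We twist the square root of $\cO(D_{1,n})$ by the pullback of this class from the base. The new double cover is trivial along $s$, so $s$ lifts to it.

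Away from the ramification divisor, the vertical tangent bundle of $X_{1,n}\to C$ is pulled back from the second factor of $C\times C$. Its restriction to our section is $\varphi^*T_C$, which is trivial because $\varphi$ factors through a graph. Any differentiable section homotopic to this one has the required property.
\end{proof}

Choose $X=X_{1,n}$ as in Lemma \ref{lem:section}, and let $\Sigma$ be a closed oriented surface of genus $g-10n-1$. Remove a fibrewise tubular neighbourhood of the section from $X$, and one of a constant section from $C\times\Sigma$. Both neighbourhoods are trivial disc bundles over $C$, so the complements can be glued fibre by fibre. The result is an oriented bundle over $C$ with fibre genus $g$. A trivial disc bundle over $C$ has signature $0$, so by Novikov additivity the new bundle has signature
\[
\sigma(X)+\sigma(C\times\Sigma)=4n.
\]
This proves Theorem \ref{thmB}. Main Theorem \ref{main2} is the case $n=1$. \qed

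\section{Proof of Main Theorem \ref{main3}}

By Lemma \ref{lem:cover} it suffices to construct two even branch pairs: one of type $(3,2,16)$ over a curve of genus $5$, and one of type $(3,4,16)$ over a curve of genus $3$. All cohomology in this section has coefficients in $\F$.

\subsection{Fibre genus six}

Equation \eqref{eq:kunneth} can be rewritten as
\[
[\Delta]=(\alpha_1+\alpha_1')(\beta_1+\beta_1')+\alpha_2\beta_2'+\beta_2\alpha_2'.
\]
Let $B\to C$ be the \'etale cover of degree $4$ defined by $(\alpha_2,\beta_2)$, so that $B$ has genus $5$. Let $Y\to B\times C$ be the \'etale double cover defined by $\alpha_1+\alpha_1'$, and let $D$ be the preimage of $\Delta$. Each of the three terms above vanishes on $Y$, so $[D]=0$. The fibres of $Y\to B$ are connected of genus $3$. The divisor $D$ is \'etale of degree $2$ over $B$, and of degree $8$ over the second factor. The pair therefore has type $(3,2,16)$, and it is even by Lemma \ref{lem:even}.

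\subsection{Fibre genus seven}

Here we replace the diagonal by a correspondence of bidegree $(2,2)$. Let $F$ be the curve $w^2=z^8+1$, of genus $3$, and consider the involutions
\[
s_1(z,w)=\left(\frac1z,\,-\frac{w}{z^4}\right),\qquad
s_2(z,w)=\left(\frac{\sqrt{-1}}{z},\,\frac{w}{z^4}\right).
\]
A fixed point of $s_1$ would have $z^2=1$, and a fixed point of $s_2$ would have $z^2=\sqrt{-1}$. At all such points $w\neq0$ and the involution changes the sign of $w$. So both involutions are free, and the quotients $Q_j=F/s_j$ have genus $2$.

The composite $s_1s_2$ sends $(z,w)$ to $(-\sqrt{-1}\,z,-w)$. It exchanges the two points over $z=0$ and the two points over $z=\infty$, so it has no fixed point either. It follows that $F\to Q_1\times Q_2$ is injective. As $F$ is \'etale of degree $2$ over both factors, this map is a closed immersion.

Since both degrees are even, the class $[F]$ lies in $H^1(Q_1)\otimes H^1(Q_2)$. The associated correspondence $H^1(Q_1)\to H^1(Q_2)$ factors through the pushforward $H^1(F)\to H^1(Q_2)$. The image $W$ of this pushforward has dimension $3$, because $F\to Q_2$ is a connected \'etale double cover. Hence $[F]\in H^1(Q_1)\otimes W$. An alternating form on a space of dimension $3$ has a non-zero radical, so $W$ has a basis $y_1,y_2,y_3$ with $y_1y_2=0$. Write
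\[
[F]=x_1y_1'+x_2y_2'+x_3y_3',\qquad x_j\in H^1(Q_1).
\]

Choose a connected \'etale double cover $B\to Q_1$ on which $x_3$ vanishes. It has genus $3$, and the pullback $H^2(Q_1)\to H^2(B)$ is zero. Let $Y\to B\times Q_2$ be the \'etale double cover defined by $x_1+y_2'$, and let $D$ be the preimage of $F$. On $Y$ we have $x_3=0$ and $x_1=y_2'$, so
\[
[D]=y_2'y_1'+x_2x_1=0.
\]
Since $y_2\ne0$, the fibres of $Y\to B$ are connected of genus $3$. The divisor $D$ is \'etale of degree $4$ over $B$, and of degree $8$ over $Q_2$. The pair therefore has type $(3,4,16)$, and it is even by Lemma \ref{lem:even}. \qed

\end{document}
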